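\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tu}{Tu}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{known}{Theorem}
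\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\title{The asymptotic Hecke algebra and the nonabelian Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split almost simple $p$-adic group. We compute the multiplicity of every unipotent Deligne--Lusztig character in every parahoric restriction of an Iwahori-spherical standard representation of $G$. The answer is obtained by exchanging two commuting elements of the dual group. This proves, for all types at once, the Iwahori-spherical block of the conjecture that parahoric restriction commutes with the nonabelian Fourier transform. We deduce the conjecture of Ciubotaru and Opdam on formal degrees of unipotent discrete series. We also obtain the value at the identity of the basis element $t_w$ of the asymptotic Hecke algebra, for the distinguished involutions of every two-sided cell and for all elements of the finite cells.
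\end{abstract}

\section{Introduction}
Let $G$ be an almost simple group of rank $r$, split over a non-archimedean local field $F$ with residue field $\mathbb{F}_q$. Fix an Iwahori subgroup $I$ and give it volume one. Let $\Waff=W\ltimes X_*$ be the extended affine Weyl group, with simple reflections $S$, affine Hecke algebra $\HH$ and asymptotic Hecke algebra $J$.

By \cite{BK}, each basis element $t_w$ of $J$ is a Schwartz function on $G(F)$. In \cite{D2}, Dawydiak computed many values of these functions for $w$ in the lowest two-sided cell, and suggested that the other cells might satisfy similar formulas. For those cells even $t_w(1)$ is difficult. If the cell is finite, $t_w(1)$ is a combination of formal degrees, and a Springer-theoretic formula for these is a conjecture of Ciubotaru and Opdam \cite{CO1}. Behind that conjecture lies the expectation \cite{LAlmost,CO2,ACR} that Lusztig's Fourier transform for finite reductive groups corresponds, under parahoric restriction, to the exchange of two commuting elements of the dual group $G^\vee$. We prove the Iwahori-spherical part of this expectation, and derive from it formulas for formal degrees and for $t_w(1)$.

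For a nilpotent $e\in\mathfrak{g}^\vee$, let $\Bb_e$ be its Springer fibre and $Z_e$ the centralizer of an $\mathfrak{sl}_2$-triple containing $e$. For semisimple $s\in Z_e$, put
\[
A(e,s)=\pi_0\big(Z_{Z_e}(s)\big),\qquad H(e,s)=H_*(\Bb_e^s,\C).
\]
The groups $\Waff$ and $A(e,s)$ act on $H(e,s)$ and their actions commute. We normalize so that $S$ acts by $-1$ when $e$ is regular. Each irreducible $\rho$ occurring in $H(e,s)$ gives a standard representation $\pi(e,s,\rho)$ of $G(F)$, whose Iwahori invariants deform $\Hom(\rho,H(e,s))$ \cite{KL,R2}. These representations include all irreducible tempered Iwahori-spherical ones.

For $P\subsetneq S$, let $W_P$ be the finite group generated by $P$, let $K_P$ be the corresponding parahoric subgroup, and let $K_P^+$ be its pro-unipotent radical. For $x\in W_P$, let $R_x$ be the unipotent Deligne--Lusztig character of $K_P/K_P^+$. For irreducible $W_P$-modules $E,E'$, let $\chi_E$ be the corresponding principal series character, and put
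\[
R_E=\frac{1}{|W_P|}\sum_{x\in W_P}\tr(x,E)R_x,\qquad \{E,E'\}=\langle\chi_E,R_{E'}\rangle .
\]
The symmetric matrix $\{E,E'\}$ is the principal series block of Lusztig's Fourier matrix \cite[Thm.~4.23]{LBook}.

\begin{theorem}\label{thm main}
Let $\pi=\pi(e,s,\rho)$ be an Iwahori-spherical standard representation and let $P\subsetneq S$. For all $x\in W_P$,
\begin{equation}\label{eqn DL}
\big\langle \pi^{K_P^+},R_x\big\rangle=\frac{1}{|A(e,s)|}\sum_{h\in A(e,s)}\overline{\rho(h)}\,\tr\big(s^{-1}x,\,H(e,h)\big).
\end{equation}
Equivalently, for every irreducible $W_P$-module $E$,
\begin{equation}\label{eqn Fourier}
\sum_{E'}\{E',E\}\,[\pi^I:E']=\frac{1}{|A(e,s)|}\sum_{h\in A(e,s)}\overline{\rho(h)}\,\tr\big(s^{-1},\,\Hom_{W_P}(E,H(e,h))\big).
\end{equation}
Here $h$ is represented by a semisimple element of $Z_e$ commuting with $s$, and the summands do not depend on the representative.
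\end{theorem}

The two forms are equivalent because $\pi^{K_P^+}=\sum_{E'}[\pi^I:E']\chi_{E'}$ and $R_x=\sum_E\tr(x,E)R_E$.

\begin{rem}\label{rem conj}
Let $\Pi(e,s,h)=\sum_\rho\rho(h)\pi(e,s,\rho)$, where now all unipotent representations are allowed. The conjectures of \cite{CO2,ACR} predict, up to roots of unity, that the Fourier transform carries the parahoric restrictions of $\Pi(e,s,h)$ to those of $\Pi(e,h,s)$. This is an identity of matrices, with rows indexed by triples $(e,s,\rho)$ and columns by unipotent characters. Formula \eqref{eqn Fourier} is the block whose rows are Iwahori-spherical and whose columns lie in the principal series. It needs no ellipticity hypothesis. No roots of unity appear, because the exchange is taken to be $(s,h)\mapsto(h,s^{-1})$.
\end{rem}

Let $\kappa$ be the class function
\[
\kappa(x)=\frac{(1-q)^r}{\det(1-qx)}
\]
on $W$, where the determinant is taken on the reflection representation. We also view $\kappa$ as a function on $\Waff$.

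\begin{cor}[Conjecture of Ciubotaru--Opdam]\label{cor formal}
The formal degree of a unipotent discrete series representation of $G(F)$ with parameter $(e,s,\rho)$ is
\[
\frac{\dim\rho}{|A(e,s)|}\cdot\frac{1}{|W|}\sum_{x\in W}\tr\big(sx,H_*(\Bb_e)\big)\det(1-x)\,\kappa(x).
\]
\end{cor}
This is the explicit form of the assertion in \cite{CO1} that formal degrees are the Fourier transforms of elliptic fake degrees.

\subsection{Values of $t_w$ in all cells}
Write $A(e)=A(e,1)$. The nonzero total Springer representations $H_*(\Bb_e)_\xi=\Hom_{A(e)}(\xi,H_*(\Bb_e))$ form a basis of the class functions on $W$. We may therefore define rational functions $k_{e,\xi}(q)$ by
\begin{equation}\label{eqn k}
\kappa=\sum_{e,\xi}k_{e,\xi}(q)\,H_*(\Bb_e)_\xi ,
\end{equation}
with $k_{e,\xi}=0$ if $H_*(\Bb_e)_\xi=0$. Recall that two-sided cells correspond to nilpotent orbits, and that each $H(e,h)$ is a $J$-module.

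\begin{cor}\label{cor values}
Let $G$ be simply connected and let $w$ lie in the two-sided cell of $e$. Suppose that the trace of $t_w$ on every simple $J$-module is an algebraic number. This holds if $w$ is a distinguished involution, or if the cell is finite. Then $h\mapsto\tr(t_w,H(e,h))$ is the character of a representation $U_w$ of $A(e)$, and
\[
t_w(1)=\sum_\xi k_{e,\xi}(q)\dim\Hom_{A(e)}(\xi,U_w).
\]
If $w$ is a distinguished involution, then $U_w$ is a transitive permutation representation.
\end{cor}

In this sense \eqref{eqn k} is a $W$-equivariant refinement of the identity $1=\sum_d t_d$.

\begin{ex}
Let $G=\SL_n$. Then $A(e)$ is trivial, and for $e$ of Jordan type $\lambda$ the Frobenius characteristic of $H_*(\Bb_e)$ is the elementary symmetric function $e_\lambda$. Expanding $\kappa$ by the dual Cauchy identity gives, for every distinguished involution $d$ in the cell of $e$,
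\[
t_d(1)=(1-q^{-1})^n\,m_\lambda(1,q^{-1},q^{-2},\dots),
\]
where $m_\lambda$ is the monomial symmetric function. For $\lambda=(1^n)$ this is the inverse of the Poincar\'e polynomial of $W$, in agreement with \cite{D1}. The formula for other cells in \cite{D2} requires all parts of $\lambda$ to be equal.
\end{ex}

\begin{ex}
The inverse in Theorem \ref{thm main} is needed. Let $G=\SL_3$ and $e=0$, and let $s,h\in\mathrm{PGL}_3$ be commuting elements whose lifts to $\SL_3$ do not commute. For maximal $P$, the element $h$ acts on the line $H(0,s)^{W_P}$ by a cube root of unity, and all three cube roots occur as $P$ varies. The Fourier matrix is the identity. The theorem says that $s$ acts on $H(0,h)^{W_P}$ by the \emph{inverse} root of unity.
\end{ex}

\subsection{Earlier work and the method}
To our knowledge, the conjecture of Remark \ref{rem conj} has been established in type $A$ and for $\mathrm{Sp}_4$ \cite{ACR}, for $\mathrm{SO}_{2n+1}$ by Waldspurger \cite{Wa}, and for elliptic parameters of exceptional groups \cite{CO2,C}. These proofs are type by type, and they include representations without Iwahori-fixed vectors. We know of no earlier proof of Theorem \ref{thm main} or Corollary \ref{cor formal} covering the remaining classical groups, and of no uniform proof. The factor $\dim\rho$ in formal degrees was known from case-by-case computations \cite{R1,CKK,FOS}. For Iwahori-spherical representations our proof does not use them.

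We lift restriction from $\HH$ to a finite Hecke algebra to a monoidal functor between Lusztig's asymptotic categories, and then compute one trace in two ways. The functor is built from Geck's results on relative cells \cite{G1,G2}. The traces are organized by Ocneanu's tube category \cite{Oc}, and their symmetry is that of the $2$-characters of \cite{GK} and the secondary traces of \cite{BN}. The principle that monoidal functors respect Fourier transforms is familiar from subfactor theory \cite{BEK}. For finite groups of Lie type, the link between the Fourier transform and asymptotic categories is due to Lusztig \cite{LLead,LCentre} and to \cite{BFO}. Commuting pairs also describe the cocentre of $J$ \cite{BKK}.

We do not prove the full conjecture of \cite{ACR}. Representations without Iwahori-fixed vectors enter only in Corollary \ref{cor formal}, and we do not treat inner forms or disconnected maximal compact subgroups.

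\section{Notation and conventions}
\subsection{The affine and asymptotic Hecke algebras}
The algebra $\HH$ is defined over $\C[\bv^{\pm1}]$, where $\bv^2=\bq$. Let $\{C'_w\}$ be the Kazhdan--Lusztig basis whose structure constants $h_{x,y,z}$ are positive. Let $\gamma_{x,y}^z$ be the coefficient of $\bv^{a(z)}$ in $h_{x,y,z}$, so that $t_xt_y=\sum_z\gamma_{x,y}^zt_z$. We take $J=\bigoplus_\cc J_\cc$ with complex coefficients, and use the standard properties of cells from \cite{LCells}. In particular, Lusztig's homomorphism $\phi\colon\HH\to J[\bv^{\pm1}]$ satisfies
\begin{equation}\label{eqn phi}
\phi(C'_x)\,t_w=\sum_{z\in\cc}h_{x,w,z}\,t_z\qquad(w\in\cc).
\end{equation}
We write $\HH_P$, $J_P=\bigoplus_\ff J_\ff$ and $\phi_P$ for the same objects attached to $W_P$. The map $\phi_P$ is an isomorphism for real $\bv\neq0$. We use it to identify the simple modules of $J_P$, of $W_P$ and of $\HH_P|_{\bq=q}$.

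Let $\Jc_\cc$ be the category of direct sums of the simple perverse sheaves $\IC_w$, $w\in\cc$, on the affine flag variety. It is a semisimple monoidal category under truncated convolution
\[
X\bullet Y={}^pH^{a(\cc)}(X*Y)\quad\text{modulo lower cells}
\]
\cite{LTensor}. Its unit $\one$ is the sum of the $\IC_d$ over the distinguished involutions $d\in\cc$, and its complexified Grothendieck ring is $J_\cc$. The category $\Jc_\ff$ is defined in the same way for a two-sided cell $\ff$ of $W_P$.

\subsection{Equivariant bimodules}\label{subsection bimodules}
Let $Z$ be a complex reductive group, possibly disconnected, acting algebraically on a finite-dimensional semisimple algebra $B$. Write $Z(s)$ for the centralizer of $s\in Z$. Let $\Bim_Z(B)$ be the category of finite-dimensional $Z$-equivariant $B$-bimodules. It is semisimple, and rigid monoidal under $\otimes=\otimes_B$. We write $z_V$ for the action of $z\in Z$ on an object $V$.

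For $s\in Z$, call a map $\varphi$ of left $B$-modules \emph{$s$-semilinear} if $\varphi(bn)=s(b)\varphi(n)$. Let $\Tr_s(V)$ be the vector space spanned by symbols $[N,\varphi]$, where $N$ is a finite-dimensional $B$-module and $\varphi\colon N\to V\otimes N$ is $s$-semilinear. The symbols are linear in $\varphi$ and satisfy
\[
[N,(1\otimes f)\varphi]=[N',\varphi f]
\]
for $s$-semilinear $\varphi\colon N\to V\otimes N'$ and $B$-linear $f\colon N'\to N$. By semisimplicity,
\begin{equation}\label{eqn Tr}
\Tr_s(V)=\bigoplus_{L\text{ simple}}\Hom_s(L,V\otimes L),
\end{equation}
where $\Hom_s$ denotes $s$-semilinear maps. The dimension of this space depends only on the connected component of $s$, so the $\Tr_s(V)$ are the fibres of a vector bundle $\Tr(V)$ on $Z$. The bundle is equivariant for conjugation. Namely, $z\in Z$ sends $[N,\varphi]$ to $[N',(z_V\otimes u)\varphi u^{-1}]$, where $u\colon N\to N'$ is any $z$-semilinear bijection.

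Put $M_s=\Tr_s(B)$. It has a basis indexed by the simple $B$-modules fixed by $s$. The Grothendieck ring of $\Bim_Z(B)$ acts on $M_s$, commuting with $Z(s)$, by
\[
[V]\cdot[N,\varphi]=[V\otimes N,\ s_V\otimes\varphi].
\]
When $B$ is the algebra of functions on a finite $Z$-set $Y$, the category is that of equivariant vector bundles on $Y\times Y$, and $M_s=\C[Y^s]$.

We use two structure theorems.

\begin{known}[\cite{BO,BL}]\label{thm affine}
Let $\cc$ be the two-sided cell of $e$. There is a semisimple algebra $B$ with an action of $Z_e$, and a monoidal equivalence $\Jc_\cc\simeq\Bim_{Z_e}(B)$, with the following properties. For semisimple $s$, the group $Z_e(s)$ acts on $M_s$ through $A(e,s)$. The nonzero spaces $\Hom(\rho,M_s)$ are the simple $J_\cc$-modules. The pullback of $\Hom(\rho,M_s)$ along $\phi$ is $\pi(e,s,\rho)^I$ at $\bq=q$. The pullback of $M_s$ is $H(e,s)$ at $\bq=1$, compatibly with $A(e,s)$.
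\end{known}

The equivalence is proved in \cite{BO}, in the language of centrally extended sets. In \cite{BL} the simple $B$-modules are identified with the simple modules of the noncommutative Springer resolution at $e$. Thus the equivariant $K$-groups of $B$ are those of $\Bb_e$, which gives the comparison with \cite{KL}; see also \cite{BDD}. The comparison fixes the sign of the square root to which $\bv$ is specialized. We use that sign throughout, including in the realization of $t_w$ as a function. None of our arguments depends on which sign it is.

\begin{known}[\cite{LBook,LLead,BFO}]\label{thm finite}
We have $\{E,E'\}=0$ unless $E$ and $E'$ belong to the same two-sided cell $\ff$ of $W_P$. For each $\ff$, one of the following holds.
\begin{enumerate}
\item[(i)] There are a finite group $\Gg$, a finite $\Gg$-set $Y$, and a monoidal equivalence $\Jc_\ff\simeq\Bim_\Gg(\C^Y)$. The simple $J_\ff$-modules are the nonzero spaces $E(g,\sigma)=\Hom_{\Gg(g)}(\sigma,M_g)$. The characters $\sigma$ that occur are real, and
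\[
\{E(g,\sigma),E(g',\sigma')\}=\frac{1}{|\Gg(g)|\,|\Gg(g')|}\sum_{\substack{k\in\Gg\\ kg'k^{-1}\in\Gg(g)}}\sigma(kg'k^{-1})\,\sigma'(k^{-1}gk).
\]
\item[(ii)] The cell is exceptional, which requires a factor of type $E_7$ or $E_8$. As a based ring, $J_\ff$ is a matrix ring over the group ring of $\mathbb{Z}/2$. It has two simple modules, and all four values $\{E,E'\}$ equal $\frac12$.
\end{enumerate}
\end{known}

\section{Tube categories}
Let $\mathcal{C}$ be a semisimple monoidal category. Its \emph{tube category} $\Tu(\mathcal{C})$ has the same objects as $\mathcal{C}$. The space $\Tu(X,X')$ of morphisms is spanned by symbols $[U,\alpha]$, where $\alpha\colon U\otimes X\to X'\otimes U$. The symbols are linear in $\alpha$ and satisfy
\[
[U,(1\otimes f)\alpha]=[U',\alpha(f\otimes1)]\qquad\text{for }\ \alpha\colon U\otimes X\to X'\otimes U',\ \ f\colon U'\to U.
\]
Thus
\[
\Tu(X,X')=\bigoplus_{U\text{ simple}}\Hom(U\otimes X,X'\otimes U).
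\]
Composition is given by $[U',\alpha']\circ[U,\alpha]=[U'\otimes U,(\alpha'\otimes1)(1\otimes\alpha)]$. In particular $\Tu(\one,\one)$ is the complexified Grothendieck ring of $\mathcal{C}$. A morphism $f$ of $\mathcal{C}$ gives the morphism $[\one,f]$ of $\Tu(\mathcal{C})$. A monoidal functor induces a functor of tube categories.

\subsection{The tube category of equivariant bimodules}
Return to the setting of Section \ref{subsection bimodules}. A morphism $[U,\alpha]\in\Tu(V,V')$ defines a map $\Tr_s(V)\to\Tr_s(V')$ by
\[
[N,\varphi]\longmapsto[U\otimes N,\ (\alpha\otimes1)(s_U\otimes\varphi)].
\]
This map depends algebraically on $s$, is $Z$-equivariant because $\alpha$ is, and is compatible with composition. For $V=V'=B$ it is the action on $M_s$ defined above.

\begin{lem}\label{lem PW}
The functor $V\mapsto\Tr(V)$, from the tube category of $\Bim_Z(B)$ to $Z$-equivariant vector bundles on $Z$, is fully faithful.
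\end{lem}
\begin{proof}
Suppose first that $B=\C$. Then $\Tr(V)$ is the trivial bundle with fibre $V$, and $[U,\alpha]$ acts on the fibre at $s$ by the partial trace over $U$ of $\alpha\circ(s_U\otimes1)$. The claim is the Peter--Weyl isomorphism
\[
\bigoplus_U\big(\End U\otimes\Hom(V,V')\big)^Z\simeq\big(\mathcal{O}(Z)\otimes\Hom(V,V')\big)^Z.
\]

In general, work in $\Bim_Z(B\times\C)$. Its tube category contains those of $\Bim_Z(B)$ and $\Bim_Z(\C)$ as full subcategories, compatibly with $\Tr$. It suffices to show that each $V\in\Bim_Z(B)$ is a retract, in this tube category, of an object of $\Bim_Z(\C)$.

Let $U_1$ be $B$ viewed as a $(B,\C)$-bimodule, and let $U_2$ be $V$ viewed as a $(\C,B)$-bimodule. Then $V$ is a direct summand of $U_1\otimes U_2=B\otimes_\C V$, while $U_2\otimes U_1$ lies in $\Bim_Z(\C)$. The morphism
\[
[U_2,\mathrm{id}]\colon U_1\otimes U_2\to U_2\otimes U_1
\]
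is invertible. Indeed, let $U$ be a dual of $U_2$, with maps $\mathrm{ev}\colon U\otimes U_2\to\one$ and $\mathrm{coev}\colon\one\to U_2\otimes U$. Let $\alpha$ be the composite
\[
U\otimes U_2\otimes U_1\xrightarrow{\ \mathrm{ev}\ }U_1\xrightarrow{\ \mathrm{coev}\ }U_1\otimes U_2\otimes U .
\]
By the defining relation and the zigzag identities, $[U,\alpha]$ is a two-sided inverse.
\end{proof}

The next lemma is the source of the exchange in Theorem \ref{thm main}.

\begin{lem}\label{lem Lefschetz}
If $s,h\in Z$ commute, then
\[
\tr\big(h,\Tr_s(V)\big)=\tr\big(s^{-1}[V],\,M_h\big).
\]
\end{lem}
\begin{proof}
For each simple $B$-module $L$ fixed by $h$, choose an $h$-semilinear bijection $u_L\colon L\to L$. Only these $L$ contribute to the trace of $h$ on \eqref{eqn Tr}. The contribution of $L$ is the trace of
\begin{equation}\label{eqn contribution}
\varphi\longmapsto(h_V\otimes u_L)\,\varphi\,u_L^{-1}\qquad\text{on }\Hom_s(L,V\otimes L).
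\end{equation}

On the other hand, the elements $[L,u_L]$ form a basis of $M_h$. The coefficient of $[L,u_L]$ in a symbol $[N,\theta]$ is the trace of $\varphi\mapsto\theta\varphi u_L^{-1}$ on $\Hom_B(L,N)$. We have $s^{-1}[V]\cdot[L,u_L]=[N,h_V\otimes u_L]$, where $N$ is $V\otimes L$ with $b\in B$ acting as $s(b)$. Since $\Hom_B(L,N)=\Hom_s(L,V\otimes L)$, the diagonal entry of $s^{-1}[V]$ at $L$ is again the trace of \eqref{eqn contribution}.
\end{proof}

\subsection{Finite Weyl groups}
Let $\ff$ be a two-sided cell of $W_P$. For each simple $J_\ff$-module $E$, choose a primitive idempotent of $J_\ff=\Tu(\one,\one)$ acting nontrivially on $E$. It defines a summand $\one_E$ of $\one$ in the idempotent completion of $\Tu(\Jc_\ff)$.

\begin{prop}\label{prop finite}
Let $x\in\ff$. In the idempotent completion of $\Tu(\Jc_\ff)$ there is a decomposition
\[
\IC_x\simeq X''\oplus\bigoplus_{E'}\one_{E'}^{\oplus n_{E'}(x)},\qquad n_{E'}(x)=\sum_E\{E',E\}\tr(t_x,E),
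\]
in which $\Tu(\one,X'')=0$.
\end{prop}
\begin{proof}
Consider case (i) of Theorem \ref{thm finite}. By Lemma \ref{lem PW}, the completed tube category is a full subcategory of the semisimple category of equivariant vector bundles on $\Gg$. For $E'=E(g,\sigma)$, the object $\one_{E'}$ is the simple bundle supported on the class of $g$ with fibre $\sigma$ at $g$. These are all the simple summands of $\one$. So a decomposition of the stated shape exists, and $n_{E'}(x)$ is the multiplicity of $\sigma$ in $\Tr_g(\IC_x)$. By Lemma \ref{lem Lefschetz}, this multiplicity is
\[
\frac{1}{|\Gg(g)|}\sum_{h\in\Gg(g)}\overline{\sigma(h)}\,\tr(g^{-1}t_x,M_h).
\]
Write $h=kg'k^{-1}$, with $g'$ running over representatives of the conjugacy classes, and use $M_{g'}=\bigoplus_{\sigma'}\sigma'\otimes E(g',\sigma')$. As the characters are real, the result is $\sum_E\{E',E\}\tr(t_x,E)$.

In case (ii), $t_x$ is a matrix unit times an element of $\mathbb{Z}/2$. Suppose that $t_x$ is not a diagonal matrix unit. Then $t_u$ never occurs in $t_xt_u$, so $\Tu(\one,\IC_x)=0$. Also the traces of $t_x$ on the two simple modules sum to zero. If $t_x$ is a diagonal matrix unit, then $\IC_x$ is a summand of $\one$, and $t_x$ has trace one on both simple modules. So $\IC_x$ is the sum of the two objects $\one_{E'}$. Both cases agree with the formula.
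\end{proof}

\section{Parahoric restriction}
Fix $P\subsetneq S$, a two-sided cell $\ff$ of $W_P$, and the two-sided cell $\cc$ of $e$. Write each $w\in\Waff$ as $w=w_Py$, with $w_P\in W_P$ and $y$ of minimal length in $W_Py$. Below, $y$ always denotes such a minimal representative.

\subsection{A monoidal functor}
\begin{lem}[Geck \cite{G1,G2}]\label{lem Geck}
\begin{enumerate}
\item[(a)] The span of the $C'_w$ with $w_P\leq_{LR}\ff$ is stable under left multiplication by $\HH_P$ and right multiplication by $\HH$.
\item[(b)] For $x\in W_P$ and $u\in\ff$,
\[
C'_xC'_{uy}\equiv\sum_{u'\in\ff}h_{x,u,u'}\,C'_{u'y}
\]
modulo the span of the $C'_w$ with $w_P<_{LR}\ff$.
\end{enumerate}
\end{lem}
\begin{proof}
We recall the argument. By \cite{G1}, the span in (a) is the right ideal of $\HH$ generated by the $C'_u$ with $u\in W_P$ and $u\leq_{LR}\ff$. This gives (a). Moreover, the subquotient spanned by the $C'_{uy}$ with $u\in\ff$ is $\HH_\ff\otimes_{\HH_P}\HH$, where $\HH_\ff$ is the cell bimodule. In it, $C'_{uy}$ is the unique bar-invariant element congruent to $C'_u\otimes\bv^{-\ell(y)}T_y$ modulo $\bv^{-1}$ times the $\C[\bv^{-1}]$-lattice spanned by such tensors.

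The left action $t_z\cdot C'_u=\sum_{u'}\gamma_{z,u}^{u'}C'_{u'}$ of $J_\ff$ on $\HH_\ff$ commutes with the right action of $\HH_P$ \cite{LCells}. So it extends to the tensor product, where it preserves the lattice and commutes with the bar involution. By uniqueness, $t_z\cdot C'_{uy}=\sum_{u'}\gamma_{z,u}^{u'}C'_{u'y}$. Since $C'_x$ acts on $\HH_\ff$ through $\phi_P$, part (b) follows.
\end{proof}

Put
\[
\Sigma=\Sigma_\ff=\{w\in\cc\mid w_P\in\ff\}.
\]
By (a), $\Sigma$ is a union of right cells. By (b), it is also a union of sets $\Gamma y$, where $\Gamma\subset\ff$ is a left cell of $W_P$. Let $\one_\Sigma$ be the sum of the $\IC_d$ over the distinguished involutions $d\in\Sigma$.

\begin{prop}\label{prop functor}
There is a monoidal functor $\Phi\colon\Jc_\ff\to\one_\Sigma\bullet\Jc_\cc\bullet\one_\Sigma$ whose effect $\psi\colon J_\ff\to J_\cc$ on Grothendieck rings satisfies
\begin{equation}\label{eqn psi}
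\psi(t_x)\,t_{uy}=\sum_{u'\in\ff}\gamma_{x,u}^{u'}\,t_{u'y}\qquad(x\in\ff,\ uy\in\Sigma).
\end{equation}
\end{prop}
\begin{proof}
Let $D$ be the Iwahori-equivariant derived category of the affine flag variety, and let $D_P\subset D$ be the subcategory generated by the $\IC_x$ with $x\in W_P$. Let $D'$ be the thick subcategory generated by the $\IC_w$ with $w\leq_{LR}\cc$ and $w_P\leq_{LR}\ff$. Let $D''\subset D'$ be generated by those $\IC_w$ among them for which $w\notin\Sigma$. By Lemma \ref{lem Geck} (a), both are stable under convolution with $D_P$ on the left and with $D$ on the right.

The quotient $Q=D'/D''$ inherits the perverse $t$-structure, and the simple objects of its heart are the $\IC_w$ with $w\in\Sigma$. Let $\mathcal{M}$ be the category of their direct sums. By Lemma \ref{lem Geck} (b), left convolution with $\IC_x$ vanishes on $Q$ if $x<_{LR}\ff$. If $x\in\ff$, it raises perverse degrees by at most $a(\ff)$. Similarly, right convolution with $\IC_z$ vanishes if $z<_{LR}\cc$, and raises perverse degrees by at most $a(\cc)$ if $z\in\cc$. For $X\in\Jc_\ff$, $N\in\mathcal{M}$ and $Y\in\Jc_\cc$, put
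\[
X\circ N={}^pH^{a(\ff)}(X*N),\qquad N\bullet Y={}^pH^{a(\cc)}(N*Y).
\]
These lie in $\mathcal{M}$ by the decomposition theorem. Every bracketing of a product of several such factors is canonically the perverse cohomology of the total convolution in the highest possible degree. Hence the associativity constraint of $D$ induces associativity constraints for the two actions and between them, and these satisfy the pentagon identities.

As a right $\Jc_\cc$-module, $\mathcal{M}$ is the subcategory $\one_\Sigma\bullet\Jc_\cc$ of $\Jc_\cc$. Put $\Phi(X)=X\circ\one_\Sigma$. Then $X\circ N\simeq X\circ(\one_\Sigma\bullet N)\simeq\Phi(X)\bullet N$, and so
\[
\Phi(X)\bullet\Phi(X')\simeq X\circ(X'\circ\one_\Sigma)\simeq\Phi(X\bullet X').
\]
The pentagon identities say that these isomorphisms are compatible with associativity. Formula \eqref{eqn psi} is the coefficient of $\bv^{a(\ff)}$ in Lemma \ref{lem Geck} (b). It shows that $\Phi(\one)\simeq\one_\Sigma$, so $\Phi$ is unital \cite[\S2.4]{EGNO}.
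\end{proof}

\begin{lem}\label{lem branching}
Let $M$ be a finite-dimensional $J_\cc$-module and $E$ a simple $J_\ff$-module. Specialize $\bv$ to any nonzero real number. Then the multiplicity space of $E$ in the restriction of $\phi^*M$ to $\HH_P$ is isomorphic to $\Hom_{J_\ff}(E,\psi^*M)$. The isomorphism may be chosen equivariant for any finite group of automorphisms of $M$.
\end{lem}
\begin{proof}
Choose a total order on the cells of $W_P$ refining $\leq_{LR}$. The sets $\Sigma_\ff$ then filter $J_\cc$ by right ideals which are direct summands. By \eqref{eqn phi} and Lemma \ref{lem Geck}, this filtration is stable under left multiplication by $\phi(\HH_P)$. By \eqref{eqn psi}, $\HH_P$ acts on the subquotient indexed by $\ff$ through $\psi\circ\phi_P$. Now tensor with $M$ over $J_\cc$, and use that the specialization of $\HH_P$ is semisimple.
\end{proof}

The following property of $\Phi$ does not hold for general monoidal functors. It is the categorical counterpart of the fact that $\pi^{K_P^+}$ lies in the principal series when $\pi$ is Iwahori-spherical.

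\begin{lem}\label{lem block}
For $X\in\Jc_\ff$, the space $\Tu(\one,\Phi X)$ is spanned by composites $\Phi(\eta)\circ t$ with $\eta\in\Tu(\one,X)$ and $t\in\Tu(\one,\Phi\one)$.
\end{lem}
\begin{proof}
We have $\Tu(\one,\Phi X)=\bigoplus_w\Hom(\IC_w,\Phi X\bullet\IC_w)$, and only $w\in\Sigma$ contribute. Write such a $w$ as $uy$. Let $\Gamma$ be the left cell of $u$ in $W_P$, and let $d\in\Gamma$ be its distinguished involution. Then $dy\in\Sigma$.

By \eqref{eqn psi}, the functor $U\mapsto\Phi(U)\bullet\IC_{dy}$ sends $\IC_{u'}$ to $\IC_{u'y}$ for every $u'\in\Gamma$. It is therefore fully faithful on the subcategory spanned by $\Gamma$, which contains $\IC_u$ and $X\bullet\IC_u$. So every morphism $\IC_w\to\Phi X\bullet\IC_w$ has the form $\Phi(\alpha)\bullet1$ for some $\alpha\colon\IC_u\to X\bullet\IC_u$. Its class in the tube category is $\Phi([\IC_u,\alpha])\circ[\IC_{dy},\mathrm{id}]$.
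\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
\begin{proof}[Proof of Theorem \ref{thm main}]
Identify $\Jc_\cc$ with $\Bim_{Z_e}(B)$ by Theorem \ref{thm affine}, and let $x\in\ff$. We compute the multiplicity of $\rho$ in the $Z_e(s)$-module $\Tr_s(\Phi\,\IC_x)$ in two ways.

First apply $\Tr\circ\,\Phi$ to the decomposition in Proposition \ref{prop finite}. This is possible because idempotents of equivariant vector bundles split. The summand $\one_{E'}$ gives a bundle whose fibre at $s$ is $\Hom_{J_\ff}(E',\psi^*M_s)$. By Lemma \ref{lem branching}, $\rho$ occurs in this fibre with multiplicity $[\pi^I:E']$.

Let $\mathcal{Q}$ be the bundle given by $X''$. The projector $p$ onto $X''$ annihilates $\Tu(\one,\IC_x)$. By Lemma \ref{lem block}, $\Phi(p)$ annihilates $\Tu(\one,\Phi\,\IC_x)$. By Lemma \ref{lem PW}, there is thus no nonzero equivariant map $\Tr(B)\to\mathcal{Q}$. The conjugacy class of $s$ is closed in the affine variety $Z_e$, and $Z_e$ is reductive. So every $Z_e(s)$-equivariant map $M_s\to\mathcal{Q}_s$ extends to an equivariant map of bundles, and must vanish. Since $\rho$ occurs in $M_s$, it does not occur in $\mathcal{Q}_s$. The multiplicity is therefore
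\begin{equation}\label{eqn first}
\sum_{E'}n_{E'}(x)\,[\pi^I:E']=\sum_E\tr(t_x,E)\sum_{E'}\{E',E\}\,[\pi^I:E'] .
\end{equation}

Second, for semisimple $h\in Z_e(s)$ put
\[
\Theta_E(h)=\tr\big(s^{-1},\Hom_{W_P}(E,H(e,h))\big).
\]
Lemmas \ref{lem Lefschetz} and \ref{lem branching} give
\[
\tr\big(h,\Tr_s(\Phi\,\IC_x)\big)=\tr\big(s^{-1}\psi(t_x),M_h\big)=\sum_E\tr(t_x,E)\,\Theta_E(h).
\]
The left side is a regular function of $h$. The right side is an algebraic number, because $s$ acts through the finite group $A(e,h)$. Hence this function factors through $A(e,s)$. The characters of the simple $J_\ff$-modules are linearly independent, so each $\Theta_E$ factors through $A(e,s)$ as well. The multiplicity of $\rho$ is therefore
\begin{equation}\label{eqn second}
\sum_E\tr(t_x,E)\,\frac{1}{|A(e,s)|}\sum_{h\in A(e,s)}\overline{\rho(h)}\,\Theta_E(h).
\end{equation}

Expressions \eqref{eqn first} and \eqref{eqn second} agree for all $x\in\ff$. Linear independence of characters now gives \eqref{eqn Fourier} for every $E$ belonging to $\ff$. As $\ff$ was arbitrary, the theorem follows.
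\end{proof}

\section{Formal degrees and values at the identity}
The regular character of a finite reductive group is a combination of Deligne--Lusztig characters, and $R_x(1)=\vol(K_P)\kappa(x)$. So any unipotent representation $V$ of $K_P/K_P^+$ satisfies
\begin{equation}\label{eqn dim}
\frac{\dim V}{\vol(K_P)}=\frac{1}{|W_P|}\sum_{x\in W_P}\kappa(x)\,\langle V,R_x\rangle .
\end{equation}

\subsection{Proof of Corollary \ref{cor formal}}
\begin{proof}[Proof of Corollary \ref{cor formal}]
Suppose first that $\pi=\pi(e,s,\rho)$ is an Iwahori-spherical discrete series representation. Then $Z_e(s)=A(e,s)$ is finite. Let $W'=W\ltimes Q^\vee$ be the subgroup of $\Waff$ generated by $S$. Its index $m$ is the order of the centre of $G^\vee$. The Euler--Poincar\'e formula \cite{SS,R1} for the formal degree $d(\pi)$ reads
\[
m\,d(\pi)=\sum_{P\subsetneq S}(-1)^{r-|P|}\frac{\dim\pi^{K_P^+}}{\vol(K_P)} .
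\]
The factor $m$ appears because the complex with terms compactly induced from the $\pi^{K_P^+}$ resolves the sum of the $m$ unramified twists of $\pi$. By \eqref{eqn dim} and \eqref{eqn DL},
\[
m\,d(\pi)=\frac{1}{|A(e,s)|}\sum_{h\in A(e,s)}\overline{\rho(h)}\,\epsilon(h),\qquad
\epsilon(h)=\sum_{P\subsetneq S}(-1)^{r-|P|}\tr\big(s^{-1},(H(e,h)\otimes\kappa)^{W_P}\big).
\]
Here we expand $\kappa$ as $(1-q)^r\sum_iq^i\,\mathrm{Sym}^i\mathfrak{t}$, where $\mathfrak{t}$ is the reflection representation, and argue coefficient by coefficient.

The Coxeter complex of $W'$ is contractible. Hence $\epsilon(h)$ is the alternating trace of $s^{-1}$ on
\[
H^*(W',H(e,h)\otimes\kappa)=H^*(Q^\vee,H(e,h)\otimes\kappa)^W .
\]
The lattice $Q^\vee$ is the root lattice of $G^\vee$. Its generalized eigenvalues on $H(e,h)$ are given by the $W$-conjugates of $h$. So the cohomology vanishes unless $h$ is central in $G^\vee$. If $h$ is central, then $H(e,h)=H_*(\Bb_e)$ and $Q^\vee$ acts unipotently. The alternating sum of the $H^i(Q^\vee,\C)$ has character $\det(1-x)$, so in this case
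\[
\epsilon(h)=\frac1{|W|}\sum_{x\in W}\tr\big(s^{-1}x,H_*(\Bb_e)\big)\det(1-x)\,\kappa(x).
\]
We may replace $s^{-1}$ by $s$, since $H_*(\Bb_e)$ is defined over $\mathbb{Q}$ and $x$ is conjugate to $x^{-1}$. There are $m$ central elements, and $\rho$ is trivial on them. This proves the formula for $\pi$.

For a general unipotent discrete series representation we use \cite{FOS}, by which the formal degree divided by $\dim\rho$ depends only on $(e,s)$. The member of the packet with trivial $\rho$ is Iwahori-spherical, so the general case follows.
\end{proof}

\subsection{Proof of Corollary \ref{cor values}}
Now $G$ is simply connected, so $\Waff$ is a Coxeter group. For a finite-dimensional $J$-module $M$ and an irreducible $W_P$-module $E$, write $[M:E]$ for the multiplicity of $E$ in $\phi^*M$. By Lemma \ref{lem branching}, it is the same at $\bq=1$ and at $\bq=q$.

\begin{lem}\label{lem rigid}
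Suppose that $t\in J$ has algebraic trace on every simple $J$-module. Then there are finitely many $P_i\subsetneq S$, irreducible $W_{P_i}$-modules $E_i$, and numbers $n_i\in\C$, such that
\[
\tr(t,M)=\sum_in_i\,[M:E_i]
\]
for every finite-dimensional $J$-module $M$.
\end{lem}
\begin{proof}
At $\bq=1$ the map $\phi$ is surjective on cocentres \cite{BDD}, and pullbacks of $J$-modules span the Grothendieck group of finite-dimensional $\Waff$-modules \cite{LCells}. So there is $b\in\C[\Waff]$ having the same traces as $t$, and $b$ has algebraic trace on every finite-dimensional $\Waff$-module.

Let $T=\Hom(X_*,\C^\times)$. For $x\in W$ and $z\in T^x$, let $W_z$ be the stabilizer of $z$, and consider the character
\[
\chi_{z,x}=\sum_{\sigma\in\mathrm{Irr}\,W_z}\overline{\sigma(x)}\,\Ind_{W_z\ltimes X_*}^{\Waff}(z\otimes\sigma).
\]
These characters span all characters of $\Waff$. For $\lambda\in X_*$ and $u\in W$,
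\[
\chi_{z,x}(\lambda u)=\sum_{g\in W,\ g^{-1}ug=x}(gz)(\lambda).
\]
The function $z\mapsto\chi_{z,x}(b)$ on $T^x$ is regular and has algebraic values, so it is locally constant.

The element $\lambda u$ has finite order exactly when $\lambda$ is trivial on the identity component of $T^u$. So the terms of $b$ of finite order contribute a locally constant function of $z$. The terms of infinite order contribute a combination of characters of $T^x$ that are nontrivial on its identity component. The latter contribution must vanish, and we may discard these terms from $b$.

Every element of finite order is conjugate into some $W_P$. Modulo commutators, $\C[W_P]$ is spanned by primitive idempotents. This gives the lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor values}]
The hypothesis holds for a distinguished involution because $t_w$ is then an idempotent. It holds in a finite cell because $J_\cc$ is then a finite-dimensional algebra defined over $\mathbb{Q}$.

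Put $U_w=\Tr_1(\IC_w)$. By Lemma \ref{lem Lefschetz}, its character is $h\mapsto\tr(t_w,M_h)$. This character takes algebraic values, so $U_w$ is a representation of $A(e)$. If $w$ is a distinguished involution, then $\IC_w$ is a simple summand of the unit $B$. It is the sum of the simple factors of $B$ in one $Z_e$-orbit, and by \eqref{eqn Tr}, $U_w$ is the permutation representation on this orbit.

Apply Lemma \ref{lem rigid} to $t_w$. Let $\varepsilon_i$ be a primitive idempotent of $\HH_{P_i}|_{\bq=q}$ belonging to $E_i$. The Schwartz functions $t_w$ and $\sum_in_i\varepsilon_i$ have the same trace on every irreducible tempered representation. By the Plancherel formula they have the same value at $1$. By \eqref{eqn dim} and the symmetry of the Fourier matrix,
\[
\varepsilon_i(1)=\frac{\chi_{E_i}(1)}{\vol(K_{P_i})}=\sum_{E'}\{E',E_i\}\,\langle\kappa,E'\rangle_{W_{P_i}} .
\]
The lattice $X_*$ acts unipotently on each $H(e',1)$, so \eqref{eqn k} is also an identity of class functions on $\Waff$. Substitute it for $\kappa$, and apply \eqref{eqn Fourier} with $s=1$. This gives
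\[
\varepsilon_i(1)=\sum_{e',\xi}k_{e',\xi}(q)\,\frac{1}{|A(e')|}\sum_{h\in A(e')}\overline{\xi(h)}\,[H(e',h):E_i].
\]
Multiply by $n_i$ and sum over $i$. We obtain
\[
t_w(1)=\sum_{e',\xi}k_{e',\xi}(q)\,\frac{1}{|A(e')|}\sum_{h\in A(e')}\overline{\xi(h)}\,\tr\big(t_w,H(e',h)\big).
\]
Only $e'=e$ contributes, and for $e'=e$ the inner average is $\dim\Hom_{A(e)}(\xi,U_w)$.
\end{proof}

\end{document}
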